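\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title[Positive isotropic curvature and surface groups]{Positive isotropic
curvature, bounded two-forms and surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathbf i}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
We give a short proof that no surface group of positive genus embeds in the
fundamental group of a compact manifold of dimension $\geq 4$ with positive
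isotropic curvature (PIC). The proof applies a Bochner formula to a closed
two-form that minimizes a convex functional. It uses neither minimal surfaces
nor the Ricci flow.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

The purpose of this paper is to give a direct proof of the following
restriction on manifolds of positive isotropic curvature. All manifolds are
connected and without boundary.

\begin{thm}\label{thm:main}
If $M$ is a compact Riemannian manifold of dimension $n\geq 4$ with positive
isotropic curvature, and $\Sigma$ is a compact Riemann surface of genus
$\geq 1$, then no subgroup of $\pi_1(M)$ is isomorphic to $\pi_1(\Sigma)$.
\end{thm}

For $n\geq5$ this is the main theorem of Fraser and Wolfson \cite{FW}, the case
of the torus being due to Fraser \cite{F}. Their method is to minimize area on
a finite cover of $\Sigma$ of large systole, and then to destabilize the
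minimizer with a section obtained from the Riemann--Roch theorem. There is a
step in the preprint version of \cite{FW} that we could not verify: Lemma 1.3
there chooses a connection in terms of a section that must already be
holomorphic for that connection. Moreover, Li and Wang \cite{LW} have shown
that in higher genus a large systole does not by itself force instability.
Nothing from \cite{F} or \cite{FW} is used below.

The theorem also follows from the much deeper fact, conjectured by Gromov
\cite{G}, that $\pi_1(M)$ is virtually free. This comes from the classification
by Ricci flow with surgery \cite{Ha,CTZ,B,Hu,Ch,Cho}, recently completed by
Brendle and Tsiamis \cite{BT}. For $n=5,6$ Chow and Wang \cite{CW} derive it
from an index estimate for minimal two-spheres, combined with classification
theorems for positive scalar and intermediate curvature.

\bigskip

We fix the conventions. The curvature tensor is signed so that $R_{1212}$ is a
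sectional curvature. Both $R$ and the metric $(\cdot,\cdot)$ are extended
complex multilinearly to $TM\otimes\mathbb C$. A complex subspace is
\emph{isotropic} if $(\cdot,\cdot)$ vanishes on it.

\begin{defn}[\cite{MM}]
$M$ has \emph{positive isotropic curvature} if $R(v,v',\bar v,\bar v')>0$
whenever $v,v'$ is a basis of an isotropic two-plane.
\end{defn}

Since $M$ is compact, there is then a $\kappa>0$ such that for all such $v,v'$
\begin{equation}\label{eq:pic}
R(v,v',\bar v,\bar v')\geq\kappa\big(|v|^2|v'|^2-|(v,\bar v')|^2\big).
\end{equation}

Theorem \ref{thm:main} will be deduced from an isoperimetric inequality. Fix a
smooth triangulation of $M$ and lift it to every covering space. Chains are
finite and real, with the $\ell^1$ norm.

\begin{thm}\label{thm:iso}
For $M$ as in Theorem \ref{thm:main} there is a constant $C$ such that, on any
covering $X$ of $M$, every bounded simplicial $2$-cocycle $c$ and every
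$2$-chain $S$ satisfy
\[
|c(S)|\leq C\,\|c\|_\infty\,\|\p S\|_1 .
\]
\end{thm}

A subgroup of genus $\geq2$ violates this inequality because hyperbolic
triangles have area at most $\pi$. The torus is excluded because the inequality
makes $\pi_1(M)$ word hyperbolic.

The closest precedent for our proof is the theorem of Micallef--Wang \cite{MW}
and Seaman \cite{Se} that $b_2(M)=0$ when $n$ is even; see \cite{CZ} for
weighted versions of their argument. They show that PIC makes the curvature
term in the Bochner formula for harmonic two-forms positive. This positivity
fails when $n$ is odd. We replace the harmonic form by the minimizer of a
convex functional, as in nonlinear Hodge theory \cite{SS,U}, and build the
functional from the determinant $\det(I-\sqrt{-1}\,\theta)$ familiar from
Born--Infeld theory. The curvature term then becomes essentially the scalar
curvature computed in a \emph{complex} orthonormal frame. Complex orthogonal
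maps preserve isotropic planes (an invariance exploited by Wilking \cite{Wi}),
so PIC controls this term in every dimension.

\section{Proof of the theorem}

We work in orthonormal frames, sum over repeated indices, and write
$\ii=\sqrt{-1}$. Two-forms are regarded as skew matrices, with inner product
$\la\alpha,\beta\ra=\frac12\alpha_{kl}\beta_{kl}$ and operator norm
$\|\cdot\|$. For a two-form $\theta$ with $\|\theta\|<1$ put
\[
f(\theta)=-\tfrac12\log\det(I-\ii\theta),\qquad
P=(I-\ii\theta)^{-1}=a+\ii\sigma ,
\]
so that $a=(I+\theta^2)^{-1}$ is symmetric and $\sigma=\theta a$ is skew. The
spectrum of the Hermitian matrix $\ii\theta$ lies in $(-1,1)$ and is symmetric
about $0$. Hence $P\geq\frac12I$ and $a\geq I$, and $f\to\infty$ exactly when
$\|\theta\|\to1$. The derivative of $P$ in the direction of a two-form $\tau$
is $\ii P\tau P$, which gives
\begin{equation}\label{eq:der}
a'=-\sigma\tau a-a\tau\sigma,\qquad \sigma'=a\tau a-\sigma\tau\sigma,\qquad
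f'=\la\sigma,\tau\ra ,
\end{equation}
and $f''=\frac12\tr\big((P\,\ii\tau)^2\big)>0$ for $\tau\neq0$.

Two algebraic lemmas will control the curvature term and the gradient term of
the Bochner formula. The curvature term is
\[
K(\theta)=-\sigma_{kl}a_{ij}\,(R_{kjim}\theta_{ml}+R_{kjlm}\theta_{im}).
\]

\begin{lem}\label{lem:curv}
$\displaystyle 4K(\theta)\geq 2\kappa\,\frac{1+\|\theta\|}{1-\|\theta\|}-\scal$.
\end{lem}

\begin{proof}
Write $R(Y,Z)=R_{ijkl}Y_{ik}Z_{jl}$. This bilinear form on matrices is
symmetric, and it vanishes if $Y$ is symmetric and $Z$ is skew. From
$\sigma_{kl}\theta_{ml}=(a-I)_{km}$ and $a_{ij}\theta_{im}=\sigma_{jm}$ we get
$K=R(a-I,a)-R(\sigma,\sigma)$. In terms of the Cayley transform
$Q=2P-I=(I+\ii\theta)(I-\ii\theta)^{-1}$, this says
\[
4K=R(Q,Q)-\scal .
\]
The matrix $Q$ is positive Hermitian and its transpose is its inverse. The same
is therefore true of $Q^{1/2}$, so the columns $v_1,\dots,v_n$ of $Q^{1/2}$
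satisfy $(v_r,v_s)=\delta_{rs}$.

Let $R^0_{ijkl}=R_{ijkl}-\kappa(\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk})$
and $\lambda_{rs}=R^0(v_r,v_s,\bar v_r,\bar v_s)$. Apply \eqref{eq:pic} to the
isotropic pairs $v_1\pm\ii v_2$, $v_3\pm\ii v_4$ and average over the four
choices of sign. The result is
$\lambda_{13}+\lambda_{14}+\lambda_{23}+\lambda_{24}\geq0$. Summing over all
orderings of the $v_r$ gives $R^0(Q,Q)=\sum_{r,s}\lambda_{rs}\geq0$. Thus, if
$q_1\geq q_2\geq\dots\geq q_n>0$ are the eigenvalues of $Q$,
\[
R(Q,Q)\geq\kappa\big((\tr Q)^2-\tr Q^2\big)\geq2\kappa\,q_1q_2 .
\]
Finally $q_1=(1+\|\theta\|)/(1-\|\theta\|)$ and $q_2\geq1$, by the symmetry of
the spectrum of $\ii\theta$.
\end{proof}

\begin{lem}\label{lem:grad}
Let $T$ be a real tensor with $T_{ijk}=-T_{ikj}$ and
$T_{ijk}+T_{jki}+T_{kij}=0$. Let $a'_j,\sigma'_j$ be the derivatives
\eqref{eq:der} in the direction of the two-form $T_j=(T_{jkl})_{k,l}$. Then
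\[
a_{ij}\la\sigma'_j,T_i\ra-\sigma_{kl}(a'_k)_{ij}T_{jil}
\geq\tfrac1{16}|T|^2,\qquad\text{where } |T|^2=T_{ijk}T_{ijk}.
\]
\end{lem}

\begin{proof}
Put $[U,V,W]=U_{ir}V_{js}W_{lk}T_{ijl}T_{rsk}$, which is symmetric in $V$ and
$W$. By \eqref{eq:der} the first term equals
$\frac12[a,a,a]+\frac12[a,\sigma,\sigma]$. Since $a\tau\sigma$ is the transpose
of $\sigma\tau a$, and $T_{krs}=T_{srk}-T_{rsk}$, we also have
\begin{align*}
-\sigma_{kl}(a'_k)_{ij}T_{jil}
&=\sigma_{kl}\sigma_{ir}a_{js}\,T_{krs}(T_{ijl}+T_{jil})\\
&=\sigma_{ir}a_{js}\sigma_{lk}\,(T_{ijl}+T_{jil})(T_{rsk}-T_{srk})
=[\sigma,a,\sigma]-[a,\sigma,\sigma].
\end{align*}
The cross terms cancel because $\sigma\otimes a\otimes\sigma$ is symmetric.
The sum of the two terms is therefore
\[
\tfrac12\big([a,a,a]-[a,\sigma,\sigma]+[\sigma,a,\sigma]+[\sigma,\sigma,a]\big)
=\tfrac12[\bar P,P,P],
\]
and the Hermitian matrix $\bar P\otimes P\otimes P$ is at least $\frac18I$.
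\end{proof}

The next statement is the analytic form of Theorem \ref{thm:iso}.

\begin{thm}\label{thm:weight}
Given $A>0$ there is a constant $C=C(M,A)$ with the following property. Let $X$
be a Riemannian covering of $M$, and let $w$ be a positive, integrable, locally
Lipschitz function on $X$ with $|\n w|\leq Aw$. Let $z$ be a smooth compactly
supported two-form with $|d^*z|\leq w$. Then every bounded closed two-form
$\alpha$ satisfies
\[
\Big|\int_X\la z,\alpha\ra\Big|\leq C\sup|\alpha|\int_Xw .
\]
\end{thm}

\begin{proof}
\emph{The functional.} By Lemma \ref{lem:curv} we can fix $L>1$ so that
$K(\theta)\geq1$ whenever $f(\theta)\geq L-1$. The function $f(\theta)+t^2$ is
even and proper, vanishes at the origin, and has positive definite Hessian. So
\[
D=\{(\theta,t)\in\Lambda^2\R^n\oplus\R:\ \|\theta\|<1,\ f(\theta)+t^2\leq L\}
\]
is the unit ball of an $O(n)$-invariant norm $N$, and for $p\geq2$ the function
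$N^p$ is smooth with positive definite Hessian away from the origin. For an
arbitrary two-form $\omega$ set
\[
u=N(\omega,1),\qquad\theta=\omega/u,\qquad\text{so that}\quad
f(\theta)+u^{-2}=L,
\]
and evaluate $a,\sigma,K$ at this $\theta$. Then $u$ is comparable to
$1+|\omega|$. By homogeneity, the Hessian of $u^p$ in $\omega$ lies between
positive multiples of $u^{p-2}I$. Differentiating $f(\theta)+u^{-2}=L$ shows
that the gradient of $u$ in $\omega$ is $\rho\sigma$, where
$1/\rho=\la\sigma,\theta\ra+2u^{-2}>0$. Since $(\theta,1/u)$ stays on the
compact hypersurface $\p D$, the quantities $a,\sigma,\rho,1/\rho,K$ are
bounded, and the derivatives of $a,\sigma,\rho$ in $\omega$ are $O(1/u)$.

The exponent $p\geq2$ will be chosen below, depending only on $M$ and $A$.
Consider the reflexive Banach space of weakly closed two-forms in
$L^p(X,w\,dx)$. On it the functional
\[
\omega\longmapsto\int_X\Big(\frac1p\,wu^p-\la z,\omega\ra\Big)
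\]
is convex, continuous and coercive. Let $\omega$ be a minimizer and put
$\mu=w\rho u^{p-1}$. Then
\begin{equation}\label{eq:EL}
\int_X\la\mu\sigma-z,\beta\ra=0\qquad
\text{for all closed }\beta\in L^p(X,w\,dx).
\end{equation}
Taking $\beta=\alpha$ and using $u^{p-1}\leq1+u^p$, we see that it suffices to
prove
\begin{equation}\label{eq:goal}
\int_Xwu^p\leq C\int_Xw .
\end{equation}

\smallskip
\emph{Regularity.} We claim that $\omega\in W^{1,2}_{\rm loc}$ and
$u^{p-2}|\n\omega|^2\in L^1_{\rm loc}$. This is the usual difference quotient
argument, and the constants in this paragraph may depend on all the data. On a
coordinate ball, \eqref{eq:EL} gives
$\int\mathcal A(x,\omega)\cdot d\varphi\,dx=0$ for compactly supported
one-forms $\varphi\in W^{1,p}$. Here $\p_\xi\mathcal A(x,\xi)$ lies between
positive multiples of $(1+|\xi|)^{p-2}I$, and
$|\p_x\mathcal A|\leq C(1+|\xi|)^{p-1}$. By the $L^p$ Poincar\'e lemma
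\cite[\S4]{IL}, on this ball $\omega=d\eta$ with $\eta\in W^{1,p}$. Let
$\Delta_h$ be the difference quotient in a coordinate direction $e$, let
$\zeta$ be a smooth cutoff, and put $\Lambda=1+|\omega(x)|+|\omega(x+he)|$.
The choice $\varphi=\Delta_{-h}(\zeta^2\Delta_h\eta)$ gives
\[
\int\zeta^2\Lambda^{p-2}|\Delta_h\omega|^2\leq C\int_{\supp\zeta}
\Big(\zeta\Lambda^{p-2}|\Delta_h\omega|\,(\Lambda+|\Delta_h\eta|)
+\Lambda^{p-1}|\Delta_h\eta|\Big).
\]
By Young's inequality the left side is at most
$C\int_{\supp\zeta}(\Lambda^p+|\Delta_h\eta|^p)$, which stays bounded as
$h\to0$. The claim follows by Fatou's lemma.

\smallskip
\emph{The Bochner formula.} Put $T_{jkl}=\n_j\omega_{kl}$ and $J=d^*z$. As
$\omega$ is closed, $T$ has the symmetries of Lemma \ref{lem:grad}. They imply
$Y_{kl}T_{kil}=\la Y,T_i\ra$ for every skew $Y$. Also, almost everywhere,
\begin{equation}\label{eq:facts}
\n_k(\mu\sigma_{kl})=-J_l,\qquad \n_iu=\rho\la\sigma,T_i\ra,\qquad
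u\n_j\theta=T_j-\theta\,\n_ju,
\end{equation}
the first equation being \eqref{eq:EL} for exact $\beta$.

Let $0\leq\zeta\leq1$ be Lipschitz with compact support, and let
$B_{klij}=\mu\sigma_{kl}a_{ij}$. Pair $\zeta^2B$ with the Ricci identity
\[
(\n_k\n_j-\n_j\n_k)\omega_{il}=R_{kjim}\omega_{ml}+R_{kjlm}\omega_{im}
\]
and integrate by parts. This gives
\begin{equation}\label{eq:bochner}
\int_X\Big(\zeta^2\mu uK-\n_k(\zeta^2B_{klij})\,T_{jil}
+\n_j(\zeta^2B_{klij})\,T_{kil}\Big)=0 .
\end{equation}
To justify it, note that the integrated Ricci identity holds for
$\omega\in W^{1,2}_{\rm loc}$ and any compactly supported $W^{1,2}$ test
tensor, by smooth approximation. Use the test tensor $\chi(u/r)\zeta^2B$, where
$\chi\in C_c^\infty(\R)$ equals $1$ near $0$, and let $r\to\infty$. The
integrands are dominated on $\supp\zeta$ by a multiple of $u^p+u^{p-2}|T|^2$,
which is integrable there.

By the product rule and \eqref{eq:facts},
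\begin{multline*}
-\n_kB_{klij}\,T_{jil}+\n_jB_{klij}\,T_{kil}=J_la_{ij}T_{jil}\\
+\mu\big(a_{ij}\la\n_j\sigma,T_i\ra-\sigma_{kl}\n_ka_{ij}\,T_{jil}\big)
+\rho^{-1}\n_j(\mu a_{ij})\,\n_iu .
\end{multline*}
We estimate the three terms on the right, with a constant $C_0=C_0(M,A)$ that
does \emph{not} depend on $p$. The first is at least $-C_0w|T|$. By
\eqref{eq:facts}, $u\n_j\sigma=\sigma'_j+O(|\n u|)$ and
$u\n_ja=a'_j+O(|\n u|)$. So by Lemma \ref{lem:grad} the second is at least
\[
wu^{p-2}\big(\tfrac1{16}\rho|T|^2-C_0|T||\n u|\big).
\]
Since $a\geq I$ and $|\n(w\rho a)|\leq Cw(A+|T|/u)$, the third is at least
\[
wu^{p-2}\big((p-1)|\n u|^2-C_0(|T|+u)|\n u|\big).
\]
As $\rho$ is bounded below, we can now fix $p=p(M,A)$ so large that
\[
2C_0(|T|+u)|\n u|\leq(p-1)|\n u|^2+\rho\big(\tfrac1{32}|T|^2+\tfrac12u^2\big).
\]
Then \eqref{eq:bochner} yields
\[
\int_X\zeta^2w\rho\Big(\tfrac1{32}u^{p-2}|T|^2+(K-\tfrac12)u^p\Big)
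\leq C\int_Xw\big(\zeta^2+\zeta|\n\zeta|u^{p-1}\big)|T| .
\]
Absorb $|T|$ into the left side by Young's inequality, using $u\geq L^{-1/2}$.
Where $u\geq1$ we have $f(\theta)\geq L-1$, so $K-\frac12\geq\frac12$. Where
$u<1$ both $u^p$ and $K$ are bounded. Hence
\[
\int_X\zeta^2wu^p\leq C\int_Xw+C\int_X|\n\zeta|^2wu^p .
\]
Since $X$ is complete and $wu^p$ is integrable, we may let $\zeta\to1$ with
$\sup|\n\zeta|\to0$. This proves \eqref{eq:goal}.
\end{proof}

The remaining steps are standard and make no further use of PIC.

\begin{proof}[Proof of Theorem \ref{thm:iso}]
We turn $c$ and $S$ into smooth forms by the methods of Whitney and de Rham.
All constants depend only on $M$ and its triangulation. Take a smooth partition
of unity on $M$ subordinate to the open stars of the vertices, and lift it to a
partition $\{\phi_v\}$ indexed by the vertices of $X$. The Whitney form
\[
\alpha=\sum c(v_0,v_1,v_2)\,\phi_{v_0}\,d\phi_{v_1}\wedge d\phi_{v_2},
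\]
summed over ordered triangles, is closed and satisfies $\int_S\alpha=c(S)$
\cite[IV.27]{Wh}. Clearly $\sup|\alpha|\leq C\|c\|_\infty$.

Embed $M$ in a Euclidean space. For a small vector $t$ let $\psi_t(x)$ be the
point of $M$ nearest to $x+t$, and lift the homotopy $\psi_t$ to $X$, starting
from the identity. Let $\mathcal M\beta$ be the average of $\psi_t^*\beta$
against a smooth probability density supported near $t=0$. The operator
$\mathcal M$ commutes with $d$. Since $t\mapsto\psi_t(x)$ is a submersion,
$\mathcal M$ has a smooth bounded kernel, lifted from $M$ and supported near
the diagonal. By the homotopy formula, $\mathcal M\alpha-\alpha=d\gamma$ with
$\sup|\gamma|\leq C\sup|\alpha|$.

Define a smooth compactly supported two-form $z$ by
$\int_X\la z,\beta\ra=\int_S\mathcal M\beta$. Then
$\int_X\la d^*z,\varphi\ra=\int_{\p S}\mathcal M\varphi$ for all one-forms
$\varphi$. By Bishop's volume comparison there is an $A=A(M)$ with
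$\int_Xe^{-Ad(x,y)}dx\leq C$ for all $y\in X$. Write $\p S=\sum_{j\geq1}b_jE_j$
as a combination of distinct edges, pick points $x_j\in E_j$ and $x_0\in X$,
and for $\varepsilon>0$ set
\[
w(x)=\varepsilon e^{-Ad(x,x_0)}+C_1\sum_{j\geq1}|b_j|\,e^{-Ad(x,x_j)} .
\]
The kernel bound gives $|d^*z|\leq w$ for a suitable $C_1=C_1(M)$, and
$|\n w|\leq Aw$. By Theorem \ref{thm:weight},
\[
|c(S)|=\Big|\int_X\la z,\alpha\ra-\int_{\p S}\gamma\Big|
\leq C\|c\|_\infty\big(\varepsilon+\|\p S\|_1\big).
\]
Now let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\Gamma\subset\pi_1(M)$ is isomorphic to $\pi_1(\Sigma)$, and let
$\tilde M$ be the universal cover of $M$.

If the genus is at least two, write $\Sigma=\mathbb H^2/\Gamma$ and put
$X=\tilde M/\Gamma$. We use the straightening construction of Gromov and
Thurston. Map the vertices of $\tilde M$ equivariantly to $\mathbb H^2$, and
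extend over each simplex by normalized linear interpolation in the hyperboloid
model. This descends to a map $\Phi:X\to\Sigma$ that is an isomorphism on
$\pi_1$. Integrating the pulled back area form over triangles defines a
$2$-cocycle $c$ on $X$. Its values are signed areas of geodesic triangles, so
$\|c\|_\infty\leq\pi$. Since $\Sigma$ is a two-complex, some map
$h:\Sigma\to X$ induces $\Phi_*^{-1}$ on $\pi_1$. Since $\Sigma$ is aspherical,
$\Phi\circ h$ is homotopic to the identity. A simplicial cycle $S$ representing
$h_*[\Sigma]$ therefore has $c(S)=\operatorname{area}(\Sigma)\neq0$ and
$\p S=0$. This contradicts Theorem \ref{thm:iso}.

For the torus we use Gersten's criterion \cite[Theorem 1]{Mi}. Let $Y$ be the
universal cover of a $K(G,1)$ with finite $2$-skeleton. The criterion says that
$G$ is word hyperbolic if every bounded cellular $2$-cocycle on $Y$ with values
in $\ell^\infty$ is the coboundary of a bounded cochain. For $G=\pi_1(M)$ we
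may obtain $Y$ from $\tilde M$ by attaching cells of dimension $\geq3$. If $c$
is a bounded real $2$-cocycle, Theorem \ref{thm:iso} with $X=\tilde M$ shows
that $\p S\mapsto c(S)$ is a well defined functional of norm at most
$C\|c\|_\infty$. By the Hahn--Banach theorem, $c=\delta b$ with
$\|b\|_\infty\leq C\|c\|_\infty$. Applying this to each coordinate of an
$\ell^\infty$-valued cocycle verifies the criterion. So $\pi_1(M)$ is word
hyperbolic, and such a group does not contain $\Z\oplus\Z$
\cite[III.$\Gamma$.3.10]{BH}.
\end{proof}

\begin{rem}
Taking $X=M$ and $\p S=0$ in Theorem \ref{thm:iso} gives $b_2(M)=0$. Thus the
vanishing theorem of \cite{MW,Se} extends to odd dimensions without appeal to
the classification.
\end{rem}

\begin{thebibliography}{CTZ}

\bibitem[B]{B} S. Brendle, \emph{Ricci flow with surgery on manifolds with
positive isotropic curvature}, Ann. of Math. \textbf{190} (2019), 465--559.

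\bibitem[BT]{BT} S. Brendle and R. Tsiamis, \emph{Ricci flow on manifolds with
positive isotropic curvature in all dimensions}, arXiv:2610.02325.

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of
non-positive curvature}, Springer, 1999.

\bibitem[CTZ]{CTZ} B.-L. Chen, S.-H. Tang and X.-P. Zhu, \emph{Complete
classification of compact four-manifolds with positive isotropic curvature},
J. Differential Geom. \textbf{91} (2012), 41--80.

\bibitem[Ch]{Ch} Z. Chen, \emph{Manifolds with positive isotropic curvature of
dimension at least nine}, arXiv:2410.21078.

\bibitem[Cho]{Cho} J. H. Cho, \emph{Pinching cones for positive isotropic
curvature in dimensions seven and eight}, arXiv:2608.26598.

\bibitem[CW]{CW} T.-K. A. Chow and Y. Wang, \emph{Minimal two-spheres and
manifolds with positive isotropic curvature}, arXiv:2609.06910.

\bibitem[CZ]{CZ} T.-K. A. Chow and J. Zhu, \emph{Bandwidth and focal radius
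with positive isotropic curvature}, arXiv:2405.20129.

\bibitem[F]{F} A. Fraser, \emph{Fundamental groups of manifolds with positive
isotropic curvature}, Ann. of Math. \textbf{158} (2003), 345--354.

\bibitem[FW]{FW} A. Fraser and J. Wolfson, \emph{The fundamental group of
manifolds of positive isotropic curvature and surface groups}, Duke Math. J.
\textbf{133} (2006), 325--334; preprint version arXiv:math/0506609.

\bibitem[G]{G} M. Gromov, \emph{Positive curvature, macroscopic dimension,
spectral gaps and higher signatures}, Functional analysis on the eve of the
21st century, Vol. II, Birkh\"auser, 1996, 1--213.

\bibitem[Ha]{Ha} R. Hamilton, \emph{Four-manifolds with positive isotropic
curvature}, Comm. Anal. Geom. \textbf{5} (1997), 1--92.

\bibitem[Hu]{Hu} H. Huang, \emph{Classification of compact manifolds with
positive isotropic curvature}, arXiv:2305.18154.

\bibitem[IL]{IL} T. Iwaniec and A. Lutoborski, \emph{Integral estimates for
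null Lagrangians}, Arch. Rational Mech. Anal. \textbf{125} (1993), 25--79.

\bibitem[LW]{LW} C. Li and Y. Wang, \emph{Holomorphicity and sharp systolic
estimates for stable minimal surfaces}, arXiv:2611.41897.

\bibitem[MM]{MM} M. Micallef and J. D. Moore, \emph{Minimal two-spheres and the
topology of manifolds with positive curvature on totally isotropic two-planes},
Ann. of Math. \textbf{127} (1988), 199--227.

\bibitem[MW]{MW} M. Micallef and M. Wang, \emph{Metrics with nonnegative
isotropic curvature}, Duke Math. J. \textbf{72} (1993), 649--672.

\bibitem[Mi]{Mi} I. Mineyev, \emph{Bounded cohomology characterizes hyperbolic
groups}, Q. J. Math. \textbf{53} (2002), 59--73.

\bibitem[Se]{Se} W. Seaman, \emph{On manifolds with nonnegative curvature on
totally isotropic $2$-planes}, Trans. Amer. Math. Soc. \textbf{338} (1993),
843--855.

\bibitem[SS]{SS} L. M. Sibner and R. J. Sibner, \emph{A non-linear
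Hodge--de Rham theorem}, Acta Math. \textbf{125} (1970), 57--73.

\bibitem[U]{U} K. Uhlenbeck, \emph{Regularity for a class of non-linear
elliptic systems}, Acta Math. \textbf{138} (1977), 219--240.

\bibitem[Wh]{Wh} H. Whitney, \emph{Geometric integration theory}, Princeton
University Press, 1957.

\bibitem[Wi]{Wi} B. Wilking, \emph{A Lie algebraic approach to Ricci flow
invariant curvature conditions and Harnack inequalities}, J. Reine Angew. Math.
\textbf{679} (2013), 223--247.

\end{thebibliography}

\end{document}
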